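\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ann}{Ann}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{que}[equation]{Question}

\begin{document}

\title[Unique factorization for tensor products]{Unique factorization for tensor products of Leavitt path algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

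\begin{abstract}
We prove that a tensor product of indecomposable Leavitt path algebras of finite non-acyclic quivers over a field $k$ determines its factors, up to order, Morita equivalence and twisting by Brauer classes of sum zero. The twists can be omitted if, for example, $k$ is algebraically closed, finite, or of characteristic $2$. Over any field, two finite or infinite tensor products of Leavitt algebras $L_n$ are Morita equivalent only when they have the same factors; in particular $L_2\otimes L_2$ and $L_2\otimes L_3$ are not isomorphic. We also prove that there is no nonzero homomorphism $L_2\otimes L_2\to L_2$.
\end{abstract}

\maketitle

\section{Introduction}

The Cuntz algebra $\cO_2$ absorbs every simple, separable, nuclear, unital $C^*$-algebra \cite{KP}. Thus a tensor product of Cuntz algebras with a factor $\cO_2$ keeps no record of its other factors. The Leavitt algebras $L_n$ over a field $k$, with generators $x_i,x_i^*$ $(1\le i\le n)$ and relations $x_i^*x_j=\delta_{i,j}$ and $\sum x_ix_i^*=1$, behave differently. Ara and Corti\~nas \cite[Theorem 5.1]{AC} proved that the number of factors in a tensor product of Leavitt path algebras of finite non-acyclic quivers is a Morita invariant. This leaves open whether the factors themselves can be recovered. The first case, whether $L_2\otimes L_2\cong L_2\otimes L_3$, is posed in \cite[\S6.5]{Ab} and \cite[Question 7.3.4]{AAS}. The closest result known to us is due to Rigby \cite{Ri}, who builds on work of Matui \cite{Ma}. He shows that two finite tensor products of Leavitt algebras have the same factors if there is a \emph{diagonal-preserving} isomorphism between them, and deduces the same for $*$-isomorphisms over $\Z$.

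\medskip

In this paper we recover the factors from an arbitrary Morita equivalence. Let $E_i$ and $F_j$ be finite non-acyclic quivers whose Leavitt path algebras are indecomposable as rings. We prove that $\bigotimes_{i=1}^nL(E_i)$ and $\bigotimes_{j=1}^mL(F_j)$ are Morita equivalent if and only if $n=m$ and, after renumbering, each $L(F_i)$ is Morita equivalent to $L(E_i)\otimes\Delta_i$, where the $\Delta_i$ are central division algebras whose Brauer classes add up to zero (Theorem \ref{thm:main}). The $\Delta_i$ can be omitted if $\Br(k)$ has no $2$-torsion, if $k$ has characteristic $2$, or if $k$ contains an algebraically closed field (Corollary \ref{cor:clean}). For the algebras $L_n$ they can be omitted over every field, and infinitely many factors are allowed (Theorem \ref{thm:infinite}). In particular the algebras $L_2\otimes L_n$, whose $K$-theory vanishes, are pairwise not Morita equivalent. We do not know whether the $\Delta_i$ can always be omitted (Question \ref{que:twist}), and we do not address the classification of a single factor, for which see \cite{ALPS} and \cite{BDO}.

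\medskip

Ara and Corti\~nas also asked whether there is a unital homomorphism $L_2\otimes L_2\to L_2$ \cite[\S5]{AC}. Brownlowe and S{\o}rensen \cite{BS} excluded unital $*$-embeddings over $\Z$. We give a negative answer over every field. More generally, a tensor product with $n$ non-acyclic factors embeds in one with $m$ factors only if $n\le m$ (Corollary \ref{cor:embed}). The proof adapts the homological bound on transcendence degree of Resco \cite{Re}.

\medskip

The factorization theorem is proved in three stages. The cup product in Hochschild cohomology determines which outer derivations belong to which factor. For simple factors, we let these derivations act on the dualizing bimodule of \cite{VdB}. This produces a finitely generated sub-bimodule which splits the equivalence; the step is modelled on the intertwining argument of Ozawa and Popa for $\mathrm{II}_1$ factors \cite{OP}. The general case is reduced to the simple one by means of extensions between simple modules. For background on Leavitt path algebras we refer to \cite{AAS}.

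\medskip

\paragraph{\em Notations.} Algebras are unital algebras over a field $k$, and unadorned tensor products are over $k$. Modules are right modules unless stated otherwise, and quivers are finite. We write $R\sim S$ for $k$-linear Morita equivalence. An algebra is \emph{central} if its centre is $k$. If $V$ is a simple module, a direct sum of copies of $V$ is called \emph{$V$-isotypic}. We put $R^e=R\otimes R^{op}$, $HH^n(R,W)=\Ext^n_{R^e}(R,W)$ and $HH^n(R)=HH^n(R,R)$.

\section{Hochschild cohomology}

The following standard fact will be used throughout. It applies in particular to a central simple algebra, of any dimension, regarded as a bimodule over itself.

\begin{lem}\label{lem:dens}
Let $V$ be a simple $T$-module with $\End_T(V)=k$. Then $Z\mapsto Z\otimes V$ is an equivalence from vector spaces to $V$-isotypic modules, with inverse $\Hom_T(V,-)$. The submodules of $Z\otimes V$ are the $Z_0\otimes V$ with $Z_0\subset Z$, and all its subquotients are $V$-isotypic.
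\end{lem}

If $U_i$ has a resolution by finitely generated projective $T_i$-modules $(i=1,2)$, the K\"unneth formula \cite[XI.3.1]{CE} gives an isomorphism, compatible with products,
\[
\Ext^*_{T_1\otimes T_2}(U_1\otimes U_2,V_1\otimes V_2)\cong\Ext^*_{T_1}(U_1,V_1)\otimes\Ext^*_{T_2}(U_2,V_2).
\]
An invertible $(R,S)$-bimodule $X$, with inverse $X^*$, defines equivalences
\[
\Phi(M)=M\otimes_RX,\qquad \Psi(W)=X^*\otimes_RW\otimes_RX
\]
of modules and of bimodules. The functor $\Psi$ induces an algebra isomorphism $HH^*(R)\cong HH^*(S)$, which is compatible with $\Phi$ and the natural maps $HH^*(R)\to\Ext^*_R(M,M)$. A class \emph{acts nontrivially} on $M$ if its image under the latter map is nonzero.

Call $R$ \emph{$n$-smooth} if it has a resolution of length at most $n$ by finitely generated projective bimodules. Equivalently, $HH^*(R,-)$ commutes with filtered colimits and vanishes in degrees $>n$ (\cite[VIII.4 and VIII.6]{Br}). This is a Morita invariant property. For such $R$ put
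\[
\omega_R=HH^n(R,R^e).
\]
Dualizing the resolution shows that $\omega_R$ is a finitely presented bimodule and that $\Hom_{R^e}(\omega_R,W)\cong HH_n(R,W)$, naturally in $W$. Morita invariance of Hochschild homology therefore gives $\Psi(\omega_R)\cong\omega_S$.

We say that $R$ is \emph{pure of dimension $n$} if in addition $HH^q(R,R^e)=0$ for $q\ne n$. The dual complex is then a resolution of $\omega_R$, so $\omega_R\neq0$ and $\End_{R^e}(\omega_R)$ is the centre of $R$. Under tensor products, smoothness and purity are preserved, dimensions add, and $\omega$ is multiplicative.

\begin{lem}\label{lem:factor}
If $T$ is pure of dimension $d$ and $T\otimes Z$ is $n$-smooth, then $Z$ is $(n-d)$-smooth. If $n=d$, then $Z$ is finite-dimensional.
\end{lem}
\begin{proof}
For a $Z$-bimodule $W$ we have
\[
HH^{q+d}(T\otimes Z,T^e\otimes W)\cong HH^q(Z,\omega_T\otimes W),
\]
and $W$ is naturally a direct summand of $\omega_T\otimes W$. This gives the first assertion. A $0$-smooth algebra is separable, hence finite-dimensional \cite[II.2.1]{DI}.
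\end{proof}

Let $\delta\in\Der(R)$. A \emph{$\delta$-connection} on a bimodule $W$ is a linear map $\nabla:W\to W$ such that
\[
\nabla(awb)=\delta(a)wb+a\nabla(w)b+aw\delta(b).
\]
Two $\delta$-connections differ by a bimodule endomorphism.

Let $A$ be $1$-smooth. Then $\omega_A$ is the space of derivations $D:A\to A\otimes A$, for the outer bimodule structure, modulo inner derivations. It is a bimodule through $a*(x\otimes y)*b=xb\otimes ay$. Put $\tau(x\otimes y)=yx$. For $a\in A$ and $\delta\in\Der(A)$, the formulas
\[
\eta_a(D)=\tau(D(a)),\qquad \nabla_\delta(D)=(\delta\otimes1+1\otimes\delta)\circ D-D\circ\delta
\]
define a bimodule map $\eta_a:\omega_A\to A$ and a $\delta$-connection $\nabla_\delta$ on $\omega_A$. They satisfy
\begin{equation}\label{eq:eta}
\eta_{\delta(a)}=\delta\circ\eta_a-\eta_a\circ\nabla_\delta.
\end{equation}
Now let $R=A\otimes R'$, where $R'$ is $(n-1)$-smooth. We write $\fg_A\subset HH^1(R)$ for the space of classes of the derivations $\delta\otimes 1$. A sub-bimodule of $\omega_R=\omega_A\otimes\omega_{R'}$ is \emph{$A$-stable} if it is preserved by every $\nabla_\delta\otimes1$.

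\begin{lem}\label{lem:stable}
Let $R=A\otimes R'$ and $S=B\otimes S'$ be as above, with $S$ central and pure of dimension $n$. Let $X$ be an invertible $(R,S)$-bimodule which carries $\fg_A$ onto $\fg_B$. Then any isomorphism $\Psi(\omega_R)\cong\omega_S$ matches the $A$-stable sub-bimodules with the $B$-stable ones.
\end{lem}
\begin{proof}
Given $\delta'\in\Der(B)$, choose $\delta\in\Der(A)$ with the corresponding class, and extend both to $S$ and $R$. That the classes correspond means that there is a linear map $\nabla_X:X\to X$ with
\[
\nabla_X(rxs)=\delta(r)xs+r\nabla_X(x)s+rx\delta'(s).
\]
The formula $\phi\mapsto\delta\phi-\phi\nabla_X$ defines a similar map on $X^*=\Hom_R(X,R)$. These two maps and $\nabla_\delta\otimes1$ combine, by the Leibniz rule, into a $\delta'$-connection on $\Psi(\omega_R)\cong\omega_S$. It preserves $\Psi(\cK)$ whenever $\cK$ is $A$-stable. Since $\End_{S^e}(\omega_S)=k$, it differs from $\nabla_{\delta'}\otimes1$ by a scalar. Hence $\Psi(\cK)$ is $B$-stable. The converse follows by symmetry.
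\end{proof}

\section{Hochschild cohomology of the Leavitt path algebra}\label{sec:lpa}

Let $E$ be a quiver. The algebra $L=L(E)$ is generated by the vertices, which are orthogonal idempotents of sum $1$, and by elements $e=s(e)er(e)$ and $e^*=r(e)e^*s(e)$ for the arrows $e$. The relations are $e^*f=\delta_{e,f}r(e)$, and $v=\sum_{s(e)=v}ee^*$ when $v$ is not a sink. It is graded by $|e|=1$, $|e^*|=-1$.

For a bimodule $W$, every family $w_e\in s(e)Wr(e)$ determines a unique derivation with $\delta(v)=0$ and $\delta(e)=w_e$; one has $\delta(e^*)=-\sum_{s(f)=s(e)}e^*w_ff^*$. This gives the known resolution (cf. \cite{BD})
\[
0\to\bigoplus_{e}Ls(e)\otimes r(e)L\to\bigoplus_{v}Lv\otimes vL\to L\to0.
\]
Thus $L$ is $1$-smooth, and in particular hereditary.

Call a quiver $G$ \emph{irreducible} if it is strongly connected, has an arrow, and is not a single cycle. Then $L(G)$ is central and purely infinite simple. It is pure of dimension $1$. Indeed, the left tensor factors of a nonzero element of $HH^0(L(G),L(G)^e)$ would span a nonzero finite-dimensional left ideal, which is impossible.

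We recall the ideal structure of $L$ from \cite[Chapter 2]{AAS}. A maximal chain of hereditary saturated sets of vertices gives ideals
\begin{equation}\label{eq:chain}
0=I_0\subset I_1\subset\dots\subset I_r=L.
\end{equation}
Each $I_l$ has local units, and $L/I_l$ is the Leavitt path algebra of the quiver obtained by deleting the vertices in $I_l$. The \emph{layer} $\Lambda=I_l/I_{l-1}$ is generated as an ideal by a sum of vertices $p$, of one of the following types:
\begin{enumerate}
\item[(a)] $p$ is a sink of $E$, and $p\Lambda p=k$;
\item[(b)] $p$ is the base of a cycle, and $p\Lambda p\cong k[t,t^{-1}]$;
\item[(c)] $p$ is the sum of the vertices of an irreducible subquiver $G$, and $p\Lambda p=L(G)$.
\end{enumerate}
Sub-bimodules of $\Lambda$ correspond to ideals of $p\Lambda p$. Hence every nonzero sub-bimodule of $\Lambda$ is isomorphic to $\Lambda$. Also, a purely infinite simple $L(E)$ has a single layer, and so is Morita equivalent to some $L(G)$ with $G$ irreducible.

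By the description of the centre in \cite{CMMSS}, an indecomposable $L(E)$ is either central or a matrix algebra over $k[t,t^{-1}]$.

Let $c$ be a cycle based at $v$ and let $\mu\in k^\times$. Define $M(c,\mu)$ by the sequence
\begin{equation}\label{eq:chen}
0\to vL\xrightarrow{\ (c^*-\mu v)\cdot\ }vL\to M(c,\mu)\to0;
\end{equation}
the first map is injective, as one sees on components of top degree. These are the twisted Chen modules of \cite{Ch,AR}. They are simple, have endomorphism ring $k$, and are non-isomorphic for distinct $\mu$. A basis of $M(c,\mu)$ is indexed by the infinite paths ending in $c^\infty=cc\cdots$. A vertex fixes the paths which start at it. Up to nonzero scalars, $e^*$ prefixes the arrow $e$ to a path and $e$ deletes an initial $e$. In each case the result is zero if the operation makes no sense. For a sink $w$, the simple projective module $wL$ has the same description, in terms of the finite paths ending at $w$.

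By \eqref{eq:chen},
\begin{equation}\label{eq:ext}
\Ext^1_L(M(c,\mu),V)=Vv/Vv(c^*-\mu).
\end{equation}
Suppose that $V$ is one of the simple modules just described, and has a basis path $q$ which starts at $v$ but does not begin with $c$. Then the paths $c^mq$ span a free direct summand of the $k[c^*]$-module $Vv$, so \eqref{eq:ext} is nonzero (cf. \cite{AMT}).

For $h\in vLv$, let $\delta_h$ be the derivation which sends the first arrow $e$ of $c$ to $he$, and kills the other arrows and the vertices. Then $\delta_h(c)=hc$.

\begin{lem}\label{lem:cycle}
Let $L=L(E)$ be central and let $c$ be a cycle of $E$.
\begin{enumerate}
\item[i)] $HH^1(L)$ acts nontrivially on $M(c,1)$, and $\dim HH^1(L)\ge2$.
\item[ii)] There is a finitely presented simple module $V$ such that either we have $\Ext^1_L(M(c,\mu),V)\ne0$ for all $\mu$, or $\Ext^1_L(V,M(c,\mu))\neq0$ for all $\mu$.
\end{enumerate}
\end{lem}
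\begin{proof}
i) Let $u\in M=M(c,1)$ be the class of $v$, and let $h=c^m$ with $m\geq0$. Up to sign, $\delta_h$ acts on $M$ as the class of $u\delta_h(c^*)$ in \eqref{eq:ext}. From $c^*c=v$ we get $u\delta_h(c^*)c=-uc^m=-u$. So the coefficient of $u$ in $u\delta_h(c^*)$ is nonzero, whereas it is zero in every element of $Mv(c^*-1)$. Thus $\delta_v$ and $\delta_c$ act nontrivially. They are homogeneous of different degrees, so they are linearly independent modulo inner derivations.

ii) Suppose that $c$ has an exit. Follow $c$ from $v$, take the exit, and continue either to a sink $w$ or forever around a cycle $d$. The first alternative holds with $V=wL$ or $V=M(d,1)$.

Suppose that $c$ has no exit. Then some other cycle $d$ connects to $c$, for otherwise $v$ would generate a direct factor $M_r(k[t,t^{-1}])$ of $L$. There is an infinite path which starts at the base of $d$, does not begin with $d$, and ends in $c^\infty$. The second alternative holds with $V=M(d,1)$.
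\end{proof}

\begin{lem}\label{lem:match}
Let $A,B_1,\dots,B_m$ be central Leavitt path algebras of non-acyclic quivers, and let $R'$ be central and $n$-smooth for some $n$. Every Morita equivalence between $R=A\otimes R'$ and $S=\bigotimes_jB_j$ carries $\fg_A$ onto some $\fg_{B_j}$.
\end{lem}
\begin{proof}
By the K\"unneth formula, $HH^1(R)=\fg_A\oplus HH^1(R')$ and $HH^1(S)=\bigoplus_j\fg_{B_j}$. Since $HH^2(A)=0$, the annihilator in $HH^1(R)$ of any nonzero element of $\fg_A$ is $\fg_A$. Its dimension is at least $2$ by Lemma \ref{lem:cycle}.

If $x=\sum x_j$ and $y=\sum y_j$ lie in $HH^1(S)$, then
\[
xy=\sum_{i<j}(x_i\otimes y_j-y_i\otimes x_j)\in\bigoplus_{i<j}\fg_{B_i}\otimes\fg_{B_j}=HH^2(S).
\]
So the annihilator of $x$ is $kx$ if two of the $x_j$ are nonzero, and is $\fg_{B_j}$ if $0\neq x\in\fg_{B_j}$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:omega}
Let $A=L(G)$ with $G$ irreducible. There are a cycle $c$, based at a vertex $v$, and a nonzero left $A$-module $U$, such that the bimodule $U\otimes vA$ is a subquotient of the image $\Omega$ of
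\[
(\eta_{\delta(c)})_{\delta}:\omega_A\to\prod_{\delta\in\Der(A)}A.
\]
In particular $\Hom_{A^e}(\omega_A,A)\neq0$.
\end{lem}
\begin{proof}
Choose a cycle $c$ and an exit $f$, and base $c$ at $v=s(f)$. Let $\beta$ be a shortest path from $r(f)$ to $v$, and put $d=f\beta$. The arrow $f$ occurs in neither $\beta$ nor $c$. For $m\geq0$, the derivation $\delta_h$ with $h=dc^mc^*$ sends $c$ to $dc^m$. We project $\Omega$ to these coordinates.

Let $D:A\to A\otimes A$ be the derivation with $D(f)=v\otimes r(f)$ which kills the other arrows and the vertices. Then $\eta_{dc^m}(D)=\beta c^m$. So the projection of $\Omega$ contains $\beta^*(\beta c^m)_md=(c^md)_m$. Let $z$ be the class of this sequence in $\prod_mA/\bigoplus_mA$, and put
\[
N=\{x\in Av: xc^m=0\text{ for some }m\},\qquad U=Av/N\neq0.
\]
It suffices to show that the surjection $U\otimes vA\to AzA$, $x\otimes y\mapsto xzy$, is injective.

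Let $x_1,\dots,x_r\in Av$ be linearly independent modulo $N$. For some $m_0$ we can write $x_ic^{m_0}=\sum_j\lambda_{ij}\pi_j$, where the $\pi_j$ are distinct paths ending at $v$. The matrix $(\lambda_{ij})$ has rank $r$. For large $m$, none of the paths $\rho_j=\pi_jc^md$ is an initial segment of another, as one sees from the position of the last $f$. Hence $\rho_j^*\rho_l=\delta_{j,l}v$. If $\sum x_izy_i=0$ with $y_i\in vA$, then $\sum_{i,j}\lambda_{ij}\rho_jy_i=0$ for large $m$. Thus $\sum_i\lambda_{ij}y_i=0$ for all $j$, and all the $y_i$ vanish.
\end{proof}

\section{Simple factors}

\begin{thm}\label{thm:split}
Assume that $k$ is algebraically closed. Let $A,B_1,\dots,B_m$ be Leavitt path algebras of irreducible quivers, let $R'$ be any algebra, and let $X$ be an invertible $(A\otimes R',\bigotimes_jB_j)$-bimodule. Then, after renumbering the $B_j$,
\[
X\cong X_1\otimes X',
\]
where $X_1$ is an invertible $(A,B_1)$-bimodule and $X'$ is an invertible $(R',\bigotimes_{j\ge2}B_j)$-bimodule.
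\end{thm}
\begin{proof}
Put $R=A\otimes R'$ and $S=\bigotimes_jB_j$. The algebra $S$ is central simple and pure of dimension $m$. So $R'$ is central simple, and it is $(m-1)$-smooth by Lemma \ref{lem:factor}. By Lemma \ref{lem:match} we may assume that $\fg_A$ corresponds to $\fg_{B_1}$. Write $B=B_1$ and $S=B\otimes S'$, and fix an isomorphism $\Psi(\omega_R)\cong\omega_S$. Let $c$, $v$, $U$ and $\Omega$ be as in Lemma \ref{lem:omega}.

\smallskip
\emph{Step 1. The $S'$-bimodule $T=\Psi(U\otimes vA\otimes R')$ is $S'$-isotypic.}
We have
\[
\Hom_{A^e}(\omega_A,A)\otimes\Hom_{R'^e}(\omega_{R'},R')\cong\Hom_{S^e}(\omega_S,S)\neq0.
\]
So there is a nonzero bimodule map $\eta':\omega_{R'}\to R'$, which is surjective because $R'$ is simple. Put $\eta=\eta_c\otimes\eta'$, and let $\cK$ be the largest $A$-stable sub-bimodule of $\ker\eta$. By \eqref{eq:eta}, every $\eta_{\delta(c)}\otimes\eta'$ vanishes on $\cK$. Hence $\Omega\otimes R'$ is a quotient of $\omega_R/\cK$, and $T$ is a subquotient of $\omega_S/\Psi(\cK)$.

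By Lemma \ref{lem:stable}, $\Psi(\cK)$ is the largest $B$-stable sub-bimodule of $\ker\Psi(\eta)$. Write $\Psi(\eta)=\sum_{l=1}^t\theta_l\otimes\theta_l'$, with bimodule maps $\theta_l:\omega_B\to B$ and $\theta'_l:\omega_{S'}\to S'$. The sub-bimodule $\omega_B\otimes\bigcap_l\ker\theta'_l$ is $B$-stable and is killed by $\Psi(\eta)$, so it lies in $\Psi(\cK)$. Thus $T$ is a subquotient of $\omega_B\otimes(S')^t$, and Lemma \ref{lem:dens} applies.

\smallskip
\emph{Step 2. A finitely generated projective sub-bimodule.}
We have $T=V\otimes_{R'}vX$, where $V=X^*\otimes_AU$ is an $(S,R')$-bimodule. The modules $V$ and $vX$ are projective over $R'$, and $vX$ is projective over $S$. So $T$ is a nonzero projective right $S$-module. By Step 1, $T=Z\otimes S'$, where $Z$ is the space of elements commuting with $S'$. It follows that $Z$ is a projective right $B$-module. Choose $0\neq\zeta\in Z$ and put
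\[
Y=\{(1\otimes\phi)(\zeta):\phi\in\Hom_{R'}(vX,R')\}\subset V.
\]
A dual basis of the projective $R'$-module $vX$ shows that $Y$ is a finitely generated right $R'$-module and that $\zeta\in Y\otimes_{R'}vX\subset T$. Since $\zeta$ commutes with $S'$, we have $S'Y\subset Y$.

Now $Y\otimes_{R'}vX$ is an $(S',S)$-sub-bimodule of $T$. So it equals $Z_0\otimes S'$ for a right $B$-submodule $Z_0\subset Z$. As $B$ is hereditary, $Z_0$ is projective, and therefore $Y\otimes_{R'}vX$ is projective over $S$. Applying $-\otimes_SX^*$, we find that $vA\otimes Y$ is projective over $R$. Hence $Y$ is projective over $R'$. Being nonzero, it is a progenerator of the simple algebra $R'$.

\smallskip
\emph{Step 3. The splitting.}
Put $Y^*=\Hom_{R'}(Y,R')$. The map
\[
Y^*\to vX,\qquad\psi\mapsto(\psi\otimes1)(\zeta),
\]
is a homomorphism of $(R',S')$-bimodules, because $\zeta$ commutes with $S'$. It is injective by the definition of $Y$. Hence the $S'$-bimodule $\End_{R'}(Y)=Y\otimes_{R'}Y^*$ embeds in $T$, and so is $S'$-isotypic. Therefore $\End_{R'}(Y)=S'\otimes\Gamma$, where $\Gamma$ is the centralizer of $S'$.

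We have $S'\otimes\Gamma\sim R'$. So $\Gamma$ is simple, and it is finite-dimensional by Lemma \ref{lem:factor}. Thus $\Gamma$ is a matrix algebra over $k$, and $Y^*\subset X$ is a sum of copies of an invertible $(R',S')$-bimodule $X'$. This bimodule is simple, with endomorphism ring $k$. The sum of all its copies in $X$ is stable under $A$ and $B$, so it is the whole of the simple bimodule $X$. By Lemma \ref{lem:dens}, $X\cong X_1\otimes X'$ for an $(A,B)$-bimodule $X_1$.

Finally, $X_1\otimes R'$ is an invertible $(A\otimes R',B\otimes R')$-bimodule. So $X_1$ is a nonzero finitely generated projective $B$-module with endomorphism ring $A$. As $B$ is simple, $X_1$ is invertible.
\end{proof}

Induction gives the following.

\begin{cor}\label{cor:split}
Assume that $k$ is algebraically closed, and let $A_i$ and $B_j$ be Leavitt path algebras of irreducible quivers. If $X$ is an invertible $(\bigotimes_{i=1}^nA_i,\bigotimes_{j=1}^mB_j)$-bimodule, then $n=m$ and, after renumbering, $X$ is a tensor product of invertible $(A_i,B_i)$-bimodules.
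\end{cor}

\section{Arbitrary factors}

In this section $k$ is algebraically closed and uncountable. Our algebras have countable dimension, so their simple modules have endomorphism ring $k$, and tensor products of simple modules are simple. Let $R=\bigotimes_iA_i$ and $S=\bigotimes_jB_j$ be finite tensor products of Leavitt path algebras. Let $X$ be an invertible $(R,S)$-bimodule, and put $\Phi=-\otimes_RX$.

\begin{lem}\label{lem:product}
If the $M_i$ are simple $A_i$-modules, then $\Phi(\bigotimes M_i)\cong\bigotimes\tilde M_j$ for simple $B_j$-modules $\tilde M_j$. If all the $M_i$ are finitely presented, so are all the $\tilde M_j$.
\end{lem}
\begin{proof}
First let $P$ be any simple $R$-module, and put $\bar R=R/\Ann(P)$. For each $i$, take the first ideal in the chain \eqref{eq:chain} of $A_i$ which does not kill $P$. Let $p_i$ be the idempotent generating the corresponding layer $\Lambda_i$. Then $P=Pp_iA_i$ for all $i$, so $Pp\neq0$ for $p=\bigotimes p_i$. Thus $Pp$ is a simple module over $\bigotimes p_i\Lambda_ip_i$. The factors of type (b) are central and act by scalars. The tensor product of the factors of type (c) is simple, so it is equal to $p\bar Rp$. Since $\bar R$ is prime and $p\bar Rp$ is simple, $\bar Rp\bar R$ is the least nonzero ideal of $\bar R$.

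Apply this to $P=\bigotimes M_i$ and to $\tilde P=\Phi(P)$, obtaining $\bar R$, $p$ and $\bar S$, $q=\bigotimes q_j$. The bimodule $X$ induces an invertible $(\bar R,\bar S)$-bimodule $\bar X$. The least nonzero ideals correspond, that is, $\bar Rp\bar X=\bar Xq\bar S$. Hence $p\bar Xq$ is an invertible $(p\bar Rp,q\bar Sq)$-bimodule, and
\[
\tilde Pq\cong Pp\otimes_{p\bar Rp}p\bar Xq.
\]
Since $Pp=\bigotimes M_ip_i$, Corollary \ref{cor:split} gives $\tilde Pq\cong\bigotimes V_j$, with $V_j$ a simple $q_jB_jq_j$-module. Let $\tilde M_j$ be the simple $B_j$-module with $\tilde M_jq_j\cong V_j$. The simple modules $\tilde P$ and $\bigotimes\tilde M_j$ give the same nonzero $qSq$-module, so they are isomorphic.

By Lemma \ref{lem:dens},
\[
\Hom_{B_j}(\tilde M_j,V)\cong\Hom_S\Big(\tilde P,\,V\otimes\bigotimes_{l\neq j}\tilde M_l\Big).
\]
If $P$ is finitely presented, this functor of $V$ commutes with filtered colimits. So $\tilde M_j$ is finitely presented.
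\end{proof}

Assume now that all the $A_i$ and $B_j$ are central and come from non-acyclic quivers. By Lemma \ref{lem:match}, $R$ and $S$ have the same number of factors, and we may number them so that $\fg_{A_i}$ corresponds to $\fg_{B_i}$. Write $R=A_1\otimes R'$ and $S=B_1\otimes S'$. For each $i$, let $M_i$ be a finitely presented simple $A_i$-module on which $HH^1(A_i)$ acts nontrivially. Put
\[
\Phi\Big(\bigotimes M_i\Big)=\bigotimes\tilde M_i,\qquad M'=\bigotimes_{i\ge2}M_i,\qquad\tilde M'=\bigotimes_{i\ge2}\tilde M_i.
\]

\begin{prop}\label{prop:axis}
An $R$-module $N$ is $M'$-isotypic over $R'$ if and only if $\Phi(N)$ is $\tilde M'$-isotypic over $S'$.
\end{prop}
\begin{proof}
The $\tilde M_i$ are finitely presented. Moreover $HH^1(B_i)$ acts nontrivially on $\tilde M_i$, because $\fg_{B_i}$ acts nontrivially on $\Phi(\bigotimes M_i)$. So the situation is symmetric, and it suffices to prove one implication. Put $A=A_1$. An $R$-module which is $M'$-isotypic is a quotient of a sum of copies of $A\otimes M'$. So it is enough to treat the $(A,S)$-bimodule $T=\Phi(A\otimes M')$.

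\smallskip
\emph{Step 1. For each layer $\Lambda$ of $A$, the $S'$-module $\Phi(\Lambda\otimes M')$ is a sum of finitely presented simple modules.}
The sum of its finitely presented simple $S'$-submodules is an $(A,S)$-sub-bimodule. By Lemma \ref{lem:dens} it equals $\Phi(\Lambda_0\otimes M')$ for a sub-bimodule $\Lambda_0\subset\Lambda$. If $\Lambda_0\neq0$ then $\Lambda_0\cong\Lambda$. So we only have to find one such simple submodule. In type (a), $\Lambda$ contains the simple module $pA$, and Lemma \ref{lem:product} provides one.

In types (b) and (c), choose a cycle $c$ in $p\Lambda p$, with base $v$. Let $V$ be as in Lemma \ref{lem:cycle}(ii), and discard the value of $\mu$, if any, for which $M(c,\mu)\cong V$. Put $P_\mu=M(c,\mu)\otimes M'$ and $P'=V\otimes M'$. There is a nonzero class $x=x_1\otimes\mathrm{id}$ in $\Ext^1_R(P_\mu,P')$ or in $\Ext^1_R(P',P_\mu)$. By the K\"unneth formula and the choice of the $M_i$,
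\begin{equation}\label{eq:moves}
\fg_{A_i}\,x\neq0\qquad(i\geq2).
\end{equation}
By Lemma \ref{lem:product}, $\Phi(P_\mu)$ and $\Phi(P')$ are tensor products of finitely presented simple modules. They are not isomorphic, and $\Phi(x)\neq0$. So the K\"unneth formula shows that they differ in exactly one factor, say the $j$-th, and that $\Phi(x)$ comes from an $\Ext^1$ group over $B_j$. As $B_j$ is hereditary, $\fg_{B_j}\Phi(x)=0$. By \eqref{eq:moves}, $j=1$. Thus $\Phi(P_\mu)$ is $V'$-isotypic, where the finitely presented simple $S'$-module $V'$ is determined by $\Phi(P')$ and does not depend on $\mu$.

Put $Q=\Phi(v\Lambda\otimes M')$, and let $t$ be its endomorphism induced by left multiplication by $c^*$. If $\Lambda=I_l/I_{l-1}$, the sequence \eqref{eq:chen} for $A/I_{l-1}$ gives an exact sequence
\[
0\to Q\xrightarrow{\ t-\mu\ }Q\to\Phi(P_\mu)\to0.
\]
If $\Hom_{S'}(V',Q)$ were zero, every $\mu$ under consideration would be an eigenvalue of $t$ on $\Ext^1_{S'}(V',Q)$. This is impossible, since that space has countable dimension and $k$ is uncountable. So $V'$ embeds in $Q\subset\Phi(\Lambda\otimes M')$.

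\smallskip
\emph{Step 2. The $S'$-module $T$ is semisimple.}
We show by induction on $l$ that $I_lT=\Phi(I_l\otimes M')$ is semisimple. Let $y\in I_lT$ be an element whose class modulo $I_{l-1}T$ generates a finitely presented simple $S'$-module. The annihilator of this class is generated by finitely many elements $s_a\in S'$. Since $I_{l-1}$ has local units, there is $u\in I_{l-1}$ with $uys_a=ys_a$ for all $a$. Then $y-uy$ has the same class as $y$ and is killed by the $s_a$, so it generates a simple module. By Step 1, such elements generate $I_lT$ modulo $I_{l-1}T$.

\smallskip
\emph{Step 3.} The isotypic components of $T$ are $(A,S)$-sub-bimodules. The endomorphism ring of the bimodule $T$ is the centre of $A$, which is $k$. So there is only one component. It is $\tilde M'$-isotypic, because $\Phi(M_1\otimes M')=\tilde M_1\otimes\tilde M'$ is a quotient of $T$.
\end{proof}

\section{Applications}

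The field $k$ is again arbitrary. Let $K/k$ be a field extension, $T$ an algebra, and $\tilde M$ a simple $T\otimes K$-module with endomorphism ring $K$. We say that a $T$-module $V$ is \emph{of type $\tilde M$} if $V\otimes K$ is $\tilde M$-isotypic.

\begin{lem}\label{lem:descent}
Suppose that there is a nonzero module of type $\tilde M$. Then there is a simple $T$-module $U$ such that the modules of type $\tilde M$ are exactly the $U$-isotypic ones, and $\End_T(U)$ is a finite-dimensional central division algebra.
\end{lem}
\begin{proof}
A nonzero cyclic module of type $\tilde M$ has finite length, since this is so after extending scalars. Let $U$ be a simple submodule; then $U\otimes K\cong\tilde M^d$ for some $d$. As $U$ is finitely generated,
\[
\Hom_T(U,V)\otimes K=\Hom_{T\otimes K}(U\otimes K,V\otimes K)
\]
for every $V$. Taking $V=U$ gives $\End_T(U)\otimes K\cong M_d(K)$. If $V$ is of type $\tilde M$, then $\Hom_T(U,V)\otimes U\to V$ becomes surjective over $K$, and so is surjective.
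\end{proof}

\begin{thm}\label{thm:main}
Let $E_1,\dots,E_n$ and $F_1,\dots,F_m$ be finite non-acyclic quivers whose Leavitt path algebras are indecomposable as rings. The following are equivalent.
\begin{enumerate}
\item[i)] $L(E_1)\otimes\dots\otimes L(E_n)\sim L(F_1)\otimes\dots\otimes L(F_m)$.
\item[ii)] $n=m$, and there are a permutation $\sigma$ and finite-dimensional central division algebras $\Delta_1,\dots,\Delta_n$ such that $\sum_i[\Delta_i]=0$ in $\Br(k)$ and
\[
L(E_i)\otimes\Delta_i\sim L(F_{\sigma(i)})\qquad(1\le i\le n).
\]
\end{enumerate}
\end{thm}
\begin{proof}
Clearly ii) implies i). Assume i), put $A_i=L(E_i)$ and $B_j=L(F_j)$, and call the two products $R$ and $S$.

Each factor is central or a matrix algebra over $k[t,t^{-1}]$. So the centres of $R$ and $S$ are isomorphic Laurent polynomial rings, and the two sides have equally many factors of the second kind. Pair these off, with $\Delta_i=k$. Dividing by corresponding maximal ideals of the centres with residue field $k$ gives an equivalence between the products of the remaining factors. We may therefore assume that all factors are central.

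Let $\Phi$ be the equivalence, and let $K\supset k$ be uncountable and algebraically closed. By Lemma \ref{lem:match}, applied over $K$, we have $n=m$, and we may number the factors as in Proposition \ref{prop:axis}. Choose cycles $c_i$ in $E_i$, and put $M_i=M(c_i,1)$ and $P=\bigotimes M_i$. By Lemma \ref{lem:cycle}(i), the modules $M_i\otimes K$ satisfy the hypotheses of that proposition. Write $\Phi(P)\otimes K=\bigotimes_K\tilde M_j$.

As a $B_j$-module, $\Phi(P)$ is of type $\tilde M_j$. Let $U_j$ be the simple $B_j$-module given by Lemma \ref{lem:descent}, and put $\Delta_j=\End(U_j)$. Applying the same lemma to $S$, we see that $\bigotimes U_j$ is a finite sum of copies of the simple module $\Phi(P)$. The latter has endomorphism ring $k$. So $\bigotimes\Delta_j=\End(\bigotimes U_j)$ is a matrix algebra, that is, $\sum[\Delta_j]=0$. Likewise $\bigotimes_{j\geq2}U_j$ is a finite sum of copies of a simple $S'$-module $U'$ of type $\tilde M'$. Hence $\Delta'=\End(U')$ has Brauer class $\sum_{j\ge2}[\Delta_j]=-[\Delta_1]$.

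By Proposition \ref{prop:axis} and Lemma \ref{lem:descent}, $\Phi$ restricts to an equivalence from the $R$-modules which are $\bigotimes_{i\geq2}M_i$-isotypic over $R'$ to the $S$-modules which are $U'$-isotypic over $S'$. The first category is equivalent to that of $A_1$-modules. The functor $\Hom_{S'}(U',-)$ identifies the second with that of $B_1\otimes\Delta'$-modules. Thus $A_1\sim B_1\otimes\Delta'$, and so $A_1\otimes\Delta_1\sim B_1$. The same argument applies to every index, with the same $\Delta_j$.
\end{proof}

\begin{rem}
Indecomposability is necessary, since $(L_2\times L_2)\otimes L_3\cong L_2\otimes(L_3\times L_3)$. It is not a real restriction. Every $L(E)$ is a finite product of indecomposable Leavitt path algebras, and the acyclic ones are matrix algebras. So a tensor product of arbitrary Leavitt path algebras of finite quivers is a finite product of indecomposable blocks, each a matrix algebra or covered by Theorem \ref{thm:main}, and a Morita equivalence matches the blocks. Comparing the largest number of non-acyclic factors in a block gives \cite[Theorem 5.1]{AC}.

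Nor is $k$-linearity a restriction in Theorem \ref{thm:main}. An equivalence of rings induces an automorphism of $k$, the largest subfield of the centre. This can be undone by acting on coefficients, since the algebras are defined over the prime field.
\end{rem}

\begin{prop}\label{prop:twist}
Suppose that $L(E)\otimes\Delta\sim L(F)$, where $\Delta$ is a finite-dimensional central division algebra. Then $L(E)\sim L(F)$ in each of the following cases.
\begin{enumerate}
\item[i)] $[\Delta]$ has odd order.
\item[ii)] $k$ has characteristic $2$.
\item[iii)] $k$ contains an algebraically closed field $k_0$.
\item[iv)] $L(E)$ has a layer of type \textup{(a)} or \textup{(b)}.
\end{enumerate}
\end{prop}
\begin{proof}
The Brauer classes which do not change the Morita class of $L(E)$ form a subgroup $H\subset\Br(k)$. Every Leavitt path algebra is isomorphic to its opposite, so
\[
L(E)\otimes\Delta^{op}\sim L(F)\sim L(E)\otimes\Delta.
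\]
Hence $2[\Delta]\in H$, which proves i).

In case ii), extend scalars along the Frobenius map $k\to k$. This preserves $L(E)$ and $L(F)$. It squares Galois cocycles, and so replaces $[\Delta]$ by $2[\Delta]$. Hence $L(F)\sim L(E)\otimes\Delta^{\otimes2}\sim L(E)$.

In case iii), over $\bar k$ there is an isomorphism $L(F)\cong pM_r(L(E))p$ with $p$ a full idempotent. Both algebras are finitely generated. So $p$, its fullness and the isomorphism are all defined over a finitely generated $k_0$-subalgebra of $\bar k$. That subalgebra has a homomorphism to $k_0\subset k$, along which we specialize.

In case iv), $L(E)$ has a primitive quotient with a corner equal to $k$. So $L(E)\otimes\Delta$ has a primitive quotient whose least nonzero ideal is Morita equivalent to $\Delta$. As in the proof of Lemma \ref{lem:product}, the least nonzero ideal of a primitive quotient of $L(F)$ is Morita equivalent to a field or to some $L(G)$ with $G$ irreducible. Thus $\Delta$ is commutative, and $\Delta=k$.
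\end{proof}

\begin{cor}\label{cor:clean}
Assume that $\Br(k)$ has no element of order $2$, or that $k$ has characteristic $2$, or that $k$ contains an algebraically closed field. For quivers as in Theorem \ref{thm:main}, we have $\bigotimes_{i=1}^nL(E_i)\sim\bigotimes_{j=1}^mL(F_j)$ if and only if $n=m$ and $L(E_i)\sim L(F_{\sigma(i)})$ for some permutation $\sigma$ and all $i$.
\end{cor}

\begin{thm}\label{thm:infinite}
Let $(A_i)$ and $(B_j)$ be finite or infinite sequences of purely infinite simple Leavitt path algebras of finite quivers, with $\bigotimes A_i\sim\bigotimes B_j$. Then every Morita class of $\bar k$-algebras occurs equally often in $(A_i\otimes\bar k)$ and in $(B_j\otimes\bar k)$.

In particular, over any field and for finite or infinite sequences of integers $n_i,m_j\ge2$, the algebras $\bigotimes L_{n_i}$ and $\bigotimes L_{m_j}$ are Morita equivalent if and only if they are isomorphic, if and only if the two sequences agree up to order.
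\end{thm}
\begin{proof}
We may assume that $k=\bar k$. Call the two products $R$ and $S$, and write $R_{\le n}$ and $S_{\le m}$ for the partial products. We have $R\cong pM_r(S)p$ for some idempotent $p$. Fix $n$. Since $R_{\le n}$ is finitely generated, there is an $m$ such that $p\in M_r(S_{\le m})$ and $R_{\le n}\subset pM_r(S_{\le m})p$. By Lemma \ref{lem:dens}, applied to the bimodule $R_{\le n}$,
\[
S_{\le m}\sim pM_r(S_{\le m})p=R_{\le n}\otimes Z
\]
for a subalgebra $Z$ of $\bigotimes_{i>n}A_i$. Replace each factor by a Morita equivalent algebra of an irreducible quiver, and apply Theorem \ref{thm:split} $n$ times. We obtain distinct indices $j_1,\dots,j_n$ with $A_i\sim B_{j_i}$. So every class occurs in $(B_j)$ at least as often as in $(A_i)$, and equality follows by symmetry. The last assertion holds because $K_0(L_n)=\Z/(n-1)$ over every field.
\end{proof}

\begin{exa}
The algebras $L_2\otimes L_n$ $(n\geq2)$ are pairwise not Morita equivalent, although all their $K$-groups vanish by \cite[\S6]{AC}. In particular $L_2\otimes L_2\not\cong L_2\otimes L_3$ over every field.
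\end{exa}

We have not been able to remove the hypothesis on $k$ from Corollary \ref{cor:clean}. By Theorem \ref{thm:main}, it would suffice to answer the following affirmatively.

\begin{que}\label{que:twist}
Does $L(E)\otimes\Delta\sim L(F)$ imply $L(E)\sim L(F)$ when $[\Delta]$ has even order?
\end{que}

A counterexample would consist of two Leavitt path algebras which are Morita equivalent over $\bar k$ but not over $k$. If they were simple, then by \cite{ALPS} the determinants $\det(1-N^t)$ of their adjacency matrices $N$ would have opposite signs. Whether this can happen for Morita equivalent simple Leavitt path algebras is a well-known open problem.

\section{Embeddings}

We finish by showing that the number of factors cannot decrease under an embedding. This section uses only the $1$-smoothness of Leavitt path algebras.

\begin{thm}\label{thm:commuting}
Let $R$ be Morita equivalent to a tensor product of $m$ Leavitt path algebras of finite quivers. Then any $m+1$ pairwise commuting elements of $R$ are algebraically dependent over $k$.
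\end{thm}
\begin{proof}
Let $C=k[y_1,\dots,y_n]$ be a polynomial subalgebra of $R$. Let $K$ be its field of fractions, and let $t_i\in K$ be the image of $y_i$. The $K$-algebra $R_K=R\otimes K$ is $m$-smooth, so its global dimension is at most $m$.

The Koszul complex of $C\otimes K$ on the elements $y_i\otimes1-1\otimes t_i$ is a resolution of $K$ by free $C$-modules. Applying $-\otimes_CR$ gives a complex of finitely generated free right $R_K$-modules, with homology $\Tor^C_*(K,R)$. Since $K$ is flat over $C$, this complex is a free resolution of $K\otimes_CR$. Therefore
\[
\Ext^n_{R_K}(K\otimes_CR,R_K)=R_K\Big/\sum_iR_K(y_i\otimes 1-1\otimes t_i)=R\otimes_CK.
\]
By flatness again, the right-hand side contains $C\otimes_CK\neq0$. Hence $n\le m$.
\end{proof}

\begin{cor}\label{cor:embed}
Let $R$ be as in Theorem \ref{thm:commuting}, and let $E_1,\dots,E_n$ be non-acyclic quivers. If there is an injective homomorphism $\phi:\bigotimes_{i=1}^nL(E_i)\to R$, unital or not, then $n\le m$. In particular, there is a nonzero homomorphism $L_2^{\otimes n}\to L_2^{\otimes m}$ if and only if $n\le m$.
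\end{cor}
\begin{proof}
Choose a cycle $c_i$ in each $E_i$. These are commuting, algebraically independent elements of the tensor product. If a polynomial $g$ vanishes on the $\phi(c_i)$, then multiplying by $\phi(1)$ gives $\phi(g(c_1,\dots,c_n))=0$, and so $g=0$. Now apply Theorem \ref{thm:commuting}. For the last assertion, note that $L_2^{\otimes n}$ is simple.
\end{proof}

Reduction modulo a maximal ideal shows that there is also no unital homomorphism $L_2\otimes L_2\to L_2$ over any nonzero commutative ground ring. This contains the non-embedding theorem over $\Z$ of \cite{BS}.

\end{document}
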